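\documentclass[11pt,a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}

\numberwithin{equation}{section}
\numberwithin{proposition}{section}
\numberwithin{lemma}{section}

\title{Trace fields of Teichm\"uller curves of bounded area}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $V$ be an algebraically primitive Teichm\"uller curve of hyperbolic area at most $A$, in the moduli space of any genus. We show that the trace field of $V$ has degree bounded in terms of $A$ over the abelian field determined by the orders of the cone points of $V$, and that the systole of $V$ is bounded below in terms of $A$. Both bounds are uniform in the genus and in the cone orders. We also prove the degree bound for arbitrary Teichm\"uller curves whose systole and cylinder moduli are bounded below.
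\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and earlier work}

Let $X$ be a closed translation surface of genus $g\geq 2$. The derivatives of its orientation-preserving affine automorphisms form a Fuchsian group $\Gamma\leq \PSL_2(\R)$, the Veech group. If $\Gamma$ is a lattice, then $X$ is a \emph{lattice surface} and the orbifold $V=\Gamma\backslash\HH$ is a \emph{Teichm\"uller curve} in the moduli space $\mathcal M_g$. The \emph{trace field} $K=\Q(\tr\gamma:\gamma\in\Gamma)$ is totally real of degree at most $g$. When the degree equals $g$, we call $X$ and $V$ \emph{algebraically primitive}.

Much is known about such curves when the genus is fixed. Calta \cite{calta} and McMullen \cite{mcmullen} found infinitely many in genus $2$. After work of Matheus and Wright \cite{MW} and of Bainbridge, Habegger and M\"oller \cite{BHM}, among others, Eskin, Filip and Wright \cite{EFW} proved that there are only finitely many in each genus $g\geq 3$. Results that hold across all genera are rarer and usually concern special strata. A recent example is Lee's classification \cite{lee} in the hyperelliptic components with two zeros.

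A second natural measure of size is the hyperbolic \emph{area} of $V$. Smillie and Weiss \cite[Corollary 1.4]{SW} proved that each stratum contains only finitely many Teichm\"uller curves of bounded area, a result that they also credit to McMullen. They point out that Veech's examples \cite{veech} prevent this from holding across genera. Indeed, for a prime $p\geq5$, the double regular $p$-gon has genus $(p-1)/2$, its Veech group is the $(2,p,\infty)$ triangle group, and
\[
\operatorname{area}(V)<\pi,\qquad K=\Q\bigl(\cos(2\pi/p)\bigr).
\]
Here the trace field is large for a visible reason, namely a cone point of large order. The question studied in this article is whether there can be any other reason.

Similar questions have been considered for semi-arithmetic Fuchsian groups, a class that contains all lattice Veech groups. Belolipetsky, Cosac, D\'oria and Teixeira Paula \cite{BCDT} prove finiteness under bounds for the area, the so-called stretch, and the number of real places at which the group is unbounded. A lattice with cusps is unbounded at every real place, so for Veech groups the last hypothesis is already a bound for $[K:\Q]$.

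\subsection{The main results and methods}

Let $m_1,\dots,m_s$ be the orders of the cone points of $V$ and put
\[
K_0=\Q\bigl(\cos(2\pi/m_1),\dots,\cos(2\pi/m_s)\bigr).
\]
This is the subfield of $K$ generated by the squares of the traces of the elliptic elements. Our main theorem says that it accounts for all of $K$, up to bounded degree.

\begin{theorem}\label{thm-main}
For every $A>0$ there is a constant $C(A)$ such that every algebraically primitive Teichm\"uller curve of area at most $A$, in any genus, satisfies
\[
[K:K_0]\leq C(A).
\]
\end{theorem}

Infinitely many signatures can have area at most $A$, and the constant is the same for all of them. The proof has two independent parts. The first concerns the \emph{systole} of $V$, the least translation length of a hyperbolic element of $\Gamma$.

\begin{theorem}\label{thm-systole}
For every $A>0$ there is $\varepsilon(A)>0$ such that every algebraically primitive Teichm\"uller curve of area at most $A$, in any genus, has systole at least $\varepsilon(A)$.
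\end{theorem}

Thus the pseudo-Anosov maps on these curves have dilatations bounded away from $1$, whereas the least dilatation in genus $g$ tends to $1$. The closest earlier result known to us is that of Leininger \cite{leininger}, who gave a uniform bound for groups generated by two positive multitwists.

The second part applies to all lattice surfaces. The \emph{normalised modulus} of a cylinder on $X$ is its modulus in affine coordinates in which it is horizontal and the stabiliser of its direction in $\Gamma$ is generated by $\bigl(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\bigr)$. On an algebraically primitive surface all normalised moduli are at least $1/2$, by Lemma \ref{lemma-moduli}.

\begin{theorem}\label{thm-general}
Let $X$ be a lattice surface whose Teichm\"uller curve has area at most $A$ and systole at least $\varepsilon$. Suppose that all normalised moduli on $X$ are at least $\varepsilon$. Then $[K:K_0]$ is bounded in terms of $A$ and $\varepsilon$.
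\end{theorem}

Theorem \ref{thm-main} shows that an infinite family of bounded area must share a basic feature of the regular polygons.

\begin{corollary}\label{cor}
With finitely many exceptions in all genera together, an algebraically primitive Teichm\"uller curve of area at most $A$ in $\mathcal M_g$ is generated by an eigenform of the deck group on a cyclic cover of $\mathbb P^1$ of degree $\gg_A g^{\pi/(A+2\pi)}$. Only finitely many algebraically primitive Teichm\"uller curves have a given orbifold Euler characteristic.
\end{corollary}

We do not prove that the polygons are the only infinite family, and our constants are not explicit.

For Theorem \ref{thm-systole}, we use the monodromy of a cusp to define an integral quadratic form on the homology of $X$. The bound for the area produces a vector of bounded norm. A short closed geodesic would then give a measure of bounded mass with integer moments, whose support reaches just beyond $[-2,2]$. We exclude this using the quantitative idempotent theorem of Green and Sanders \cite{GS}. For the spectra of symmetric integer matrices, a gap of this kind was proved by McKee and Smyth \cite{MS} through a classification.

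For Theorem \ref{thm-general}, we look for equations that determine $\Gamma$. The four sides and two diagonals of a plane quadrilateral have directions that satisfy one algebraic relation. If the quadrilateral is formed by saddle connections on $X$, these directions are cusps of $\Gamma$, and the relation is an equation for the generators of $\Gamma$. We show that no deformation of $\Gamma$ satisfies the equations coming from Delaunay quadrilaterals. To do so, we rebuild $X$ from deformed triangles, which gives a dilation surface in the sense of \cite{DFG}, and apply the extremality of pseudo-Anosov maps.

The main difficulty is to bound the degrees of these equations independently of the genus. The sizes of the cylinders may a priori vary without bound over $X$, and even around a single zero. We get around this with a pigeonhole argument over scales. It shows that the cusps in question are reached by words of bounded length, provided that a power of an elliptic or parabolic generator counts as one letter. Such a power is linear in the generator, with cyclotomic coefficients, and this is how $K_0$ enters.

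\subsection*{Notation}
We write $f\ll g$ or $f=O(g)$ if $|f|\leq Cg$ for a constant $C$. In Sections \ref{sec-complexity} and \ref{sec-proof}, implied constants depend only on $A$ and $\varepsilon$, unless a subscript indicates otherwise. For $u,v\in\R^2$ we write $u\wedge v=\det(u,v)$. The translation length of $\gamma$ is $\ell(\gamma)$, in curvature $-1$.

\section{Lattice surfaces and their cusps}\label{sec-cusps}

Let $X$ be a lattice surface, $\Sigma$ the set of zeros of its one-form, and $\Aff(X)$ its group of orientation-preserving affine automorphisms. We regard $\HH$ as the space of Euclidean norms $|\cdot|_z$ of determinant $1$ on $\R^2$, with $|\gamma u|_{\gamma z}=|u|_z$. The identity map from $|\cdot|_z$ to $|\cdot|_{z'}$ has quasiconformal dilatation $e^{d(z,z')}$. The boundary of $\HH$ is the circle of directions $\mathbb P^1(\R)$, and a vector shrinks along a ray that tends to its direction.

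By Veech \cite{veech}, the directions of the saddle connections on $X$ are exactly the cusps of $\Gamma$. The saddle connections in each such direction cut $X$ into cylinders with commensurable moduli.

\subsection{Cylinders}

We call $v\in\R^2$ a \emph{cusp vector} if its direction is a cusp whose stabiliser is generated by $u\mapsto u+(v\wedge u)v$. This generator moves $z$ by the distance $d$ given by $2\sinh(d/2)=|v|_z^2$.

If $V$ has area at most $A$, then for each cusp vector $v$ there is a cusp vector $v'$ with
\begin{equation}\label{eq-partner}
0<|v\wedge v'|\leq A.
\end{equation}
To see this, take $v=(1,0)$ and let $c$ be the least non-zero value of $|v\wedge\gamma v|$ for $\gamma\in\Gamma$. In the upper half plane, the region $\operatorname{Im}z>1/c$ modulo $z\mapsto z+1$ embeds in $V$ and has area $c$.

Let $Z$ be a maximal cylinder in the direction of $v$. We write $\pm w_Zv$ for the holonomy of its core curve, with $w_Z>0$. We put $h_Z=|v\wedge u|$, where $u$ is the holonomy of a segment crossing $Z$. The normalised modulus of $Z$ is $\mu_Z=h_Z/w_Z$. The next lemma compares two transverse cylinder decompositions, in the manner of \cite{SW}.

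\begin{lemma}\label{lemma-adjacent}
Suppose that $V$ has area at most $A$ and that all normalised moduli are at least $\varepsilon$. If a saddle connection lies on the boundaries of two cylinders $Z_1$ and $Z_2$, then $h_{Z_1}\leq (A/\varepsilon)^2h_{Z_2}$.
\end{lemma}

\begin{proof}
Let the saddle connection have holonomy $cv$ with $c>0$, and choose $v'$ as in \eqref{eq-partner}. The saddle connection crosses some cylinder $Z'$ in the direction of $v'$ from one side to the other, so $h_{Z'}\leq Ac$. Some closed leaf of $Z'$ crosses $Z_1$, so $h_{Z_1}\leq Aw_{Z'}\leq A^2c/\varepsilon$. Finally, $c\leq w_{Z_2}\leq h_{Z_2}/\varepsilon$.
\end{proof}

\subsection{Algebraically primitive surfaces}

By M\"oller \cite{moeller}, there is an $\Aff(X)$-invariant decomposition
\begin{equation}\label{eq-splitting}
H_1(X,\R)=\bigoplus_{\sigma\colon K\to\R}H_\sigma\ \oplus H',
\end{equation}
orthogonal for the intersection form $\langle\cdot,\cdot\rangle$, with $\bigoplus H_\sigma$ defined over $\Q$. Holonomy identifies $H_{\mathrm{id}}$ with $\R^2$ and vanishes on the other summands. The representation on $H_\sigma$ is the Galois conjugate by $\sigma$ of the one on $H_{\mathrm{id}}$. The surface is algebraically primitive exactly when $H'=0$.

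For a cusp vector $v$, let $\psi\in\Aff(X)$ be the square of a lift of the generator of its stabiliser. Thus $\psi$ has derivative $u\mapsto u+2(v\wedge u)v$. The following is a form of the stable reduction theorem.

\begin{lemma}\label{lemma-moduli}
If $X$ is algebraically primitive, then $\psi$ fixes the saddle connections parallel to $v$ pointwise. In particular, $2\mu_Z$ is a positive integer for every cylinder $Z$.
\end{lemma}

\begin{proof}
Replace each cylinder parallel to $v$ by two half-infinite cylinders that meet in a node at infinity. This gives a stable curve $X_\infty$. The map $\psi$ permutes the saddle connections parallel to $v$ isometrically, so it induces an automorphism of $X_\infty$, necessarily of finite order.

Collapsing the core curves embeds $H^1(X_\infty,\mathbb C)$ equivariantly in $H^1(X,\mathbb C)$, where $\psi$ is unipotent by \eqref{eq-splitting}. Hence the automorphism acts trivially on $H^1(X_\infty,\mathbb C)$, on its quotient $H^1(X_\infty,\mathcal O)$, and therefore on $\operatorname{Pic}^0(X_\infty)$. The automorphism group of a stable curve acts faithfully on $\operatorname{Pic}^0$ by \cite[Theorem 1.13]{DM}, which proves the first claim. Since $\psi$ shifts one boundary of $Z$ by $2h_Zv$ relative to the other, we get $2h_Z\in w_Z\Z$.
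\end{proof}

\section{The systole bound}\label{sec-systole}

\subsection{Measures with integer moments}

We need the theorem of Green and Sanders \cite[Theorem 1.2]{GS} for the circle group. It says that if the Fourier coefficients of a complex measure $\mu$ on $\R/\Z$ all lie in $\{0,1\}$, then $\widehat\mu$ is a signed sum of indicator functions of cosets of subgroups of $\Z$, where the number of terms is bounded in terms of $\|\mu\|$. The same then holds if $\widehat\mu$ is integer-valued. Indeed, by Lagrange interpolation, the indicator function of each level set is a polynomial in $\widehat\mu$ whose degree and coefficients are bounded in terms of $\|\mu\|$.

\begin{proposition}\label{prop-gap}
For every $B>0$ there is $\eta>0$ with the following property. If $\nu$ is a finitely supported positive measure on $[-2,2+\eta]$, of mass at most $B$, and $\int t^k\,d\nu(t)\in\Z$ for all $k\geq0$, then $\nu$ is supported in $[-2,2]$.
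\end{proposition}

\begin{proof}
Let $L$ bound the number of cosets needed for an integer-valued $\widehat\mu$ with $\|\mu\|\leq 9B$. Let $E$ be the set of sums of $L$ elements of $\{0\}\cup\{\pm1/q:q\geq1\}$. For each such $\mu$ there is one element of $E$ that lies within $L/n$ of every average of $\widehat\mu$ over $n$ consecutive integers. As $E$ is compact and countable, we can fix $\theta\in(4B,5B)\setminus E$, and then $n$ with $L/n<\operatorname{dist}(\theta,E)$.

Suppose that there are counterexamples $\nu_i$ with $\eta_i\to0$. Write $t=\lambda+\lambda^{-1}$ and define
\[
a_i(k)=\int(\lambda^k+\lambda^{-k})\,d\nu_i(t)=b_i(k)+c_i(k)\qquad(k\in\Z),
\]
where $b_i$ is the contribution of $t\leq2$ and $c_i$ that of $t>2$. The integrand lies in $\Z[t]$, so $a_i(k)\in\Z$. The sequence $b_i$ is the Fourier transform of a measure of norm at most $2B$. The sequence $c_i$ is positive, has $c_i(0)\leq2B$, and increases to infinity for $k\geq0$. Moreover $c_i(k+1)/c_i(k)\to1$ as $i\to\infty$, uniformly in $k$.

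Let $s_i(k)$ be the average of $a_i(k+1),\dots,a_i(k+n)$. For large $i$ we have $s_i(0)<\theta$, so there is $k_i\geq1$ with
\[
s_i(k_i-1)<\theta\leq s_i(k_i).
\]
The first inequality gives $c_i(k_i)\leq\theta+2B\leq7B$. Along a subsequence, $c_i(k_i+\cdot)$ therefore converges pointwise to a constant in $[0,7B]$. By weak compactness we may also assume that $b_i(k_i+\cdot)$ converges pointwise to the Fourier transform of a measure of norm at most $2B$.

Thus $a_i(k_i+\cdot)$ converges to an integer-valued $\widehat\mu$ with $\|\mu\|\leq9B$. Its average over $\{0,\dots,n-1\}$ is at most $\theta$ and its average over $\{1,\dots,n\}$ is at least $\theta$. Both lie within $L/n$ of the same point of $E$. So does $\theta$, which is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm-systole}}\label{sec-proof-systole}

Choose $v,v'$ as in \eqref{eq-partner} and put $\Delta=|v\wedge v'|$. Let $Z$ run over the cylinders parallel to $v$, with core curves $\alpha_Z$. Define
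\begin{equation}\label{eq-form}
q(x,y)=\sum_Z2\mu_Z\langle\alpha_Z,x\rangle\langle\alpha_Z,y\rangle .
\end{equation}
By Lemma \ref{lemma-moduli}, this is an integral positive semidefinite form on $H_1(X,\Z)$, and $\psi$ is a multitwist with $q(x,y)=\pm\langle(\psi_*-1)x,y\rangle$. In particular, the planes $H_\sigma$ are orthogonal for $q$.

Let $\beta$ be the core curve of a cylinder $Z'$ parallel to $v'$, and put $n_Z=|\langle\alpha_Z,\beta\rangle|$. The curve $\alpha_Z$ crosses $Z'$ exactly $n_Z$ times, and $\beta$ crosses $Z$ exactly $n_Z$ times. Hence
\[
n_Zh_{Z'}\leq w_Z\Delta,\qquad \sum_Zn_Zh_Z=w_{Z'}\Delta,
\]
and therefore
\begin{equation}\label{eq-short}
q(\beta,\beta)=2\sum_Z\frac{n_Z^2h_Z}{w_Z}\leq\frac{2\Delta}{h_{Z'}}\sum_Zn_Zh_Z=\frac{2\Delta^2}{\mu_{Z'}}\leq4A^2.
\end{equation}
Write $\beta=\sum\beta_\sigma$ according to \eqref{eq-splitting}. The holonomy of $\beta$ is not parallel to $v$, so $\psi_*\beta_{\mathrm{id}}\neq\beta_{\mathrm{id}}$. It follows that $q(\beta_{\mathrm{id}},\beta_{\mathrm{id}})>0$.

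Now let $\gamma\in\Gamma$ be hyperbolic, with a lift $\phi\in\Aff(X)$. The integral operator $\tau=\phi_*^2+\phi_*^{-2}$ acts on $H_\sigma$ as the scalar $t_\sigma=\sigma(\tr D\phi)^2-2$. The spectral radius of a pseudo-Anosov map on homology is at most its stretch factor, so
\[
-2\leq t_\sigma\leq t_{\mathrm{id}}=2\cosh\ell(\gamma).
\]
The measure $\nu=\sum_\sigma q(\beta_\sigma,\beta_\sigma)\delta_{t_\sigma}$ has moments $q(\tau^k\beta,\beta)\in\Z$, mass at most $4A^2$, and an atom at $t_{\mathrm{id}}>2$. Proposition \ref{prop-gap} gives $2\cosh\ell(\gamma)>2+\eta$, where $\eta$ depends only on $A$. \qed

\section{The complexity of Delaunay cells}\label{sec-complexity}

From here to the end of Section \ref{sec-proof-general}, we assume the hypotheses of Theorem \ref{thm-general}.

\subsection{The thick part}

Fix $\delta<\varepsilon/4$ such that $2\delta$ is less than the Margulis constant, and put
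\[
\HH^\circ=\{z\in\HH: d(z,\gamma z)\geq\delta\text{ for all }\gamma\in\Gamma\setminus\{1\}\}.
\]
Two elements that move a common point by at most $2\delta$ generate an elementary group. Neither they nor their product is hyperbolic, so this group is cyclic, and elliptic or parabolic. It follows that $\HH^\circ$ is the complement of a family of open discs and horodiscs at mutual distance at least $\delta$. In particular, it is path-connected.

The compact surface $V^\circ=\Gamma\backslash\HH^\circ$ has bounded geometry, whatever the cone orders are. Its area and the curvature of its boundary are $O(1)$. The injectivity radius of $V$ on $V^\circ$ and the width of the boundary collars are $\gg1$. So $V^\circ$ can be triangulated by $O(1)$ triangles, each uniformly bi-Lipschitz to a standard one, and it is uniformly bi-Lipschitz to one of $O(1)$ model surfaces. In particular, its diameter is $O(1)$. Since $V$ has a cusp, at each $z\in\HH^\circ$ we have
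\begin{equation}\label{eq-thick}
|v|_z\gg1\ \text{ for every cusp vector},\qquad |v|_z\ll1\ \text{ for some cusp vector}.
\end{equation}

\begin{lemma}\label{lemma-dense}
Let $z\in\HH^\circ$. Every interval of directions of angle $\alpha$, measured by $|\cdot|_z$, contains a cusp vector $v$ with $|v|_z\ll_\alpha1$.
\end{lemma}

\begin{proof}
On the circle of radius $R$ about $z$, consider the arc that corresponds to the middle third of the interval. A disc or horodisc that does not contain $z$ meets this circle in an arc of angle $O(e^{-R/2})$. So if $R$ is large in terms of $\alpha$, our arc contains a point $z'\in\HH^\circ$.

Take a cusp vector with $|v|_{z'}\ll1$. Use $z$-orthonormal coordinates whose first axis is the endpoint of the ray from $z$ through $z'$. Then $|v|_{z'}^2=e^{-R}v_1^2+e^Rv_2^2$, so that $v_1\ll e^{R/2}$ and $v_2\ll e^{-R/2}$. As $|v|_z\gg1$, the angle between $v$ and the first axis is $O(e^{-R/2})$. This proves the lemma for a suitable $R\ll_\alpha1$.
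\end{proof}

On each model surface, choose a base point and standard generators $a_i,b_i,c_j$ of the fundamental group, with the $c_j$ going around the boundary curves. We obtain a point $o\in\HH^\circ$ and $O(1)$ generators of $\Gamma$. The defining relations are $\prod[a_i,b_i]\prod c_j=1$, together with $c_j^{m_j}=1$ for the elliptic $c_j$.

\begin{lemma}\label{lemma-words}
Let $z$ be joined to $o$ by a path of length $O(1)$ in $\HH^\circ$. Suppose that the ray from $z$ to a cusp $\xi$ spends time $O(1)$ in $\HH^\circ$. Then $\xi=\gamma\xi_j$, where $\xi_j$ is the fixed point of a parabolic $c_j$ and $\gamma$ is a product of $O(1)$ factors of the form $a_i^{\pm1}$, $b_i^{\pm1}$ or $c_k^n$ with $n\in\Z$.
\end{lemma}

\begin{proof}
The ray meets $O(1)$ of the removed discs and horodiscs, as these are $\delta$-separated. Stop it when it reaches the horodisc at $\xi$, and replace its passage through each of the others by an arc of the boundary. Together with the path from $o$, this projects to a concatenation of $O(1)$ paths in $V^\circ$. Each of them has length $O(1)$ or lies in a boundary curve. On the model surface, such a concatenation is represented by a word of the stated form.
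\end{proof}

\subsection{Empty regions}

An \emph{empty} region on $X$ is a convex plane set with a map to $X\setminus\Sigma$ that is locally a translation. The map need not be injective. The following lemma says that two zeros cannot be close together next to a large empty region. We allow only a bounded number of corners in the path between them, because the cone angles on $X$ are not bounded.

\begin{lemma}\label{lemma-empty}
Let $z\in\HH^\circ$ and measure lengths by any multiple of $|\cdot|_z$. Consider a path of length $d$, made of at most three straight segments, that has non-zero holonomy and meets $\Sigma$ exactly at its two ends. If an interior point $x$ of the path is the vertex of an empty quarter-disc of radius $r$, then $r\ll d$.
\end{lemma}

\begin{proof}
We may use the norm $|\cdot|_z$ itself. By Lemma \ref{lemma-dense} and \eqref{eq-thick}, there is a cusp vector with $1\ll|v|_z\ll1$ that points into the middle half of the quarter-disc, and is parallel neither to a segment of the path nor to its holonomy.

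Cut the path wherever it meets a saddle connection parallel to $v$. Each piece runs through a cylinder $Z$, and either crosses $Z$ or returns to the side it started from. A piece of the second kind contains a corner, so there are at most two of these. There is at least one piece of the first kind, since the holonomy is not parallel to $v$.

For a piece of the first kind we have $h_Z\leq|v|_zd\ll d$. The cylinders of consecutive pieces border a common saddle connection. Applying Lemma \ref{lemma-adjacent} at most twice, we get $h_Z\ll d$, and hence $w_Z\ll d$, for every piece.

Take such a cylinder $Z$ with $x$ in its closure. Every point of the closure is within $h_Z/|v|_z+w_Z|v|_z\ll d$ of $\Sigma$. On the other hand, the point at distance $r/2$ from $x$ in the direction of $v$ lies in the closure of $Z$, and it is the centre of an empty disc of radius $r/6$. Therefore $r\ll d$.
\end{proof}

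\subsection{The bound for chords}

For $z\in\HH$, let $\mathcal D(z)$ be the Delaunay decomposition of $(X,\Sigma)$ in the metric $|\cdot|_z$; see \cite[Section 4]{masur-smillie}. Its cells are convex polygons with vertices in $\Sigma$, each inscribed in the boundary of an empty open disc. An affine automorphism with derivative $\gamma$ carries $\mathcal D(z)$ to $\mathcal D(\gamma z)$. For $z'$ close to $z$, the decomposition $\mathcal D(z')$ refines $\mathcal D(z)$. A \emph{chord} is a side or a diagonal of a cell.

\begin{proposition}\label{prop-time}
Let $z\in\HH^\circ$ and let $e$ be a chord of $\mathcal D(z)$. The ray from $z$ to the direction of $e$ spends time $O(1)$ in $\HH^\circ$.
\end{proposition}

\begin{proof}
One of the two open half-discs with diameter $e$ lies in the circumscribed disc of the cell, so it is empty. Choose coordinates, conformal for $z$, in which $e=[0,1]\times\{0\}$ and this half-disc lies above $e$. The point $z_y$ of the ray at time $\log(1/y)$ is a multiple of the norm
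\[
\|(a,b)\|_y=\sqrt{a^2+(b/y)^2},\qquad 0<y\leq1.
\]
Call $y$ \emph{thick} if $z_y\in\HH^\circ$.

For $0<b\leq1/4$, follow the horizontal trajectory from $(1/2,b)$ to the right. Let $r(b)\in(9/10,\infty]$ be the abscissa at which it first meets $\Sigma$. There are finitely many horizontal separatrices, so $r$ lies below a given bound at only finitely many points of any compact interval.

We claim that there is a constant $M\ll1$, with $M\geq2$, such that
\begin{equation}\label{eq-blocked}
\min_{y\leq b\leq My}r(b)\leq M\qquad\text{for every thick }y\leq1/(4M).
\end{equation}
Otherwise the rectangle $[1/2,M]\times[y,My]$ is empty. In the norm $\|\cdot\|_y$, it contains a quarter-disc of radius $M-1$ with vertex $(1/2,y)$. The path from $(0,0)$ to $(1/2,y)$ to $(1,0)$ has length $\sqrt5$. For large $M$ this contradicts Lemma \ref{lemma-empty}, and the claim follows.

Let $\eta<1/(20M)$ be a small constant, to be fixed below. Put $N=\lfloor M/\eta\rfloor+1$ and $n=3^N$. Suppose that the ray spends more time than $\log(4M)+(n+1)\log(1/\eta)$ in $\HH^\circ$. Then there are thick values
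\[
y_1<\dots<y_{n+1}\leq1/(4M),\qquad y_j\leq\eta y_{j+1}.
\]
For $j\leq n$, let $r_j=r(b_j)$ be the minimum of $r$ on $[y_j,y_{j+1})$. By \eqref{eq-blocked} we have $r_j\leq M$, so the labels $l_j=\lfloor r_j/\eta\rfloor$ take at most $N$ values.

There are indices $i<j<n$ such that
\begin{equation}\label{eq-labels}
l_i=l_j=\min(l_i,l_{i+1},\dots,l_{j+1}).
\end{equation}
Indeed, if the least label occurs at least three times, take its first two occurrences. If not, deleting it leaves a run of at least $3^{N-1}$ consecutive indices with at most $N-1$ labels, and we conclude by induction on $N$.

Put $a=(l_i-1)\eta$ and $y=y_{j+2}$. Then $a>3/4$, and both $r_i$ and $r_j$ lie in $(a,a+2\eta]$. By \eqref{eq-labels}, the rectangle $[1/2,a]\times[b_i,y)$ is empty. Consider the path
\[
(r_i,b_i)\longrightarrow(a,b_i)\longrightarrow(a,b_j)\longrightarrow(r_j,b_j).
\]
It meets $\Sigma$ exactly at its ends, and its holonomy is non-zero because $b_i<b_j$. Since $b_j\leq\eta y$, its length in the norm $\|\cdot\|_y$ is at most $5\eta$. In the same norm, $(a,b_i)$ is the vertex of a quarter-disc of radius $1/4$ inside the empty rectangle. As $y$ is thick, Lemma \ref{lemma-empty} gives $1\ll\eta$. Fixing $\eta$ small enough, we reach a contradiction.
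\end{proof}

\section{The quadrilateral equations}\label{sec-equations}

Let $\xi_{kl}=\xi_{lk}$, for distinct $k,l\in\{1,2,3,4\}$, be six directions such that any two with exactly one index in common are different. Let $u_{kl}$ span $\xi_{kl}$. We look for four distinct points $p_k$ with $p_k-p_l$ in the direction $\xi_{kl}$. Putting $p_1=0$ and $p_k=s_ku_{1k}$, we need non-zero $s_2,s_3,s_4$ with
\[
s_k(u_{1k}\wedge u_{kl})=s_l(u_{1l}\wedge u_{kl})\qquad(2\leq k<l\leq4).
\]
Such points exist if and only if
\begin{equation}\label{eq-quad}
(u_{12}\wedge u_{23})(u_{13}\wedge u_{34})(u_{14}\wedge u_{24})
=(u_{13}\wedge u_{23})(u_{14}\wedge u_{34})(u_{12}\wedge u_{24}).
\end{equation}
This classical relation depends only on the directions and is invariant under $\PSL_2(\R)$.

Call a quadrilateral on $X$ \emph{admissible} if it is spanned by four vertices of a cell of $\mathcal D(z)$ for some $z\in\HH^\circ$. It is strictly convex, and its six directions satisfy \eqref{eq-quad}.

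\begin{proposition}\label{prop-rigid}
Let $\rho$ be an isomorphism from $\Gamma$ onto a lattice in $\PSL_2(\R)$, and let $f$ be an orientation-preserving homeomorphism of $\mathbb P^1(\R)$ with $f\gamma=\rho(\gamma)f$ for all $\gamma$. Suppose that, for every admissible quadrilateral, the images under $f$ of its six directions satisfy \eqref{eq-quad}. Then $\tr^2\rho(\gamma)=\tr^2\gamma$ for all $\gamma\in\Gamma$.
\end{proposition}

\begin{proof}
Let $\mathcal T$ be a triangulation of $X$ by saddle connections. For a triangle $T$ of $\mathcal T$, let $L_T\in\PSL_2(\R)$ be the element that agrees with $f$ on the directions of the three sides. For $w\in\HH$, let $X(\mathcal T,w)$ be the Riemann surface obtained by giving each triangle $T$ the constant conformal structure $L_T^{-1}w$.

Suppose that $\mathcal T'$ is obtained from $\mathcal T$ by flipping the diagonal of an admissible quadrilateral $Q$. We claim that there is a conformal map $X(\mathcal T,w)\to X(\mathcal T',w)$ isotopic to the identity. By hypothesis, there are four points in the plane whose six directions are the images of those of $Q$. The orientation of a labelled triangle is determined by the cyclic order of the directions of its sides, and $f$ preserves cyclic order. So each of the four triangles spanned by the new points has the same orientation as its counterpart in $Q$. Hence the new points span a convex quadrilateral $Q'$, with the vertices in the same order.

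Let $F,F'\colon Q\to Q'$ be the homeomorphisms that match the vertices and are affine on the triangles of $\mathcal T$ and $\mathcal T'$, respectively. On each triangle $T$, the linear part has positive determinant and induces $L_T$ on directions. It therefore carries the structure $L_T^{-1}w$ to $w$. The maps $F$ and $F'$ agree on the boundary of $Q$. So $F'^{-1}F$, extended by the identity, is the map we claimed.

Now let $\gamma\in\Gamma$ be hyperbolic, with a lift $\phi\in\Aff(X)$. Choose $\mathcal T$ refining $\mathcal D(o)$, so that $\phi\mathcal T$ refines $\mathcal D(\gamma o)$. Any two triangulations of a convex polygon are related by flips. Following a path from $o$ to $\gamma o$ in $\HH^\circ$ and using the local refinement property of $\mathcal D(z)$, we see that $\mathcal T$ and $\phi\mathcal T$ are related by flips in admissible quadrilaterals. Take $w$ on the axis of $\rho(\gamma)$ and consider
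\[
X(\mathcal T,w)\xrightarrow{\ \phi\ }X(\phi\mathcal T,\rho(\gamma)w)\xrightarrow{\ \mathrm{id}\ }X(\phi\mathcal T,w)\longrightarrow X(\mathcal T,w).
\]
The first map is conformal, because $L_{\phi T}=\rho(\gamma)L_T\gamma^{-1}$. The second has dilatation $e^{\ell(\rho(\gamma))}$. The third is given by the claim, so it is conformal and isotopic to the identity.

By the theorem of Bers \cite{bers}, an affine pseudo-Anosov map is absolutely extremal: for any conformal structure, a self-map isotopic to $\phi$ has dilatation at least $e^{\ell(\gamma)}$. We conclude that
\[
\ell(\rho(\gamma))\geq\ell(\gamma)\qquad\text{for all hyperbolic }\gamma\in\Gamma.
\]
Thurston \cite[Theorem 3.1]{thurston} showed that, of two different marked complete hyperbolic structures of finite area on a surface, each has a closed geodesic that is strictly longer than in the other. Applied to a torsion-free subgroup of finite index, this shows that $\rho$ preserves all translation lengths. For elliptic and parabolic elements, the squared trace is preserved by the conjugacy $f$.
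\end{proof}

\section{Proof of Theorems \ref{thm-main} and \ref{thm-general}}\label{sec-proof}

\subsection{The degree bound}\label{sec-proof-general}

Lift the generators $a_i,b_i,c_j$ to $\SL_2(\R)$ and call the resulting tuple $\rho_0$. The traces of the $c_j$ lie in the real field
\[
k=\Q\bigl(\cos(\pi/m_1),\dots,\cos(\pi/m_s)\bigr),\qquad [k:K_0]\leq2^s\ll1.
\]
Let $W_0$ be the real algebraic set of tuples $\rho$ in $\SL_2(\R)$ for which $\prod[a_i,b_i]\prod c_j$ and the traces of the $c_j$ take the same values as at $\rho_0$. It is classical that Teichm\"uller space is open among the representations with these constraints. Thus there is a neighbourhood $U$ of $\rho_0$ in $W_0$ in which each $\rho$ defines an isomorphism of $\Gamma$ onto a lattice, induced by an orientation-preserving homeomorphism $f_\rho$ of $\mathbb P^1(\R)$.

For a parabolic $c_j$, choose a column $u_j(\rho)$ of $\rho(c_j)-\frac12\tr(c_j)I$ that is non-zero at $\rho_0$. After shrinking $U$, the vector $u_j(\rho)$ spans $f_\rho(\xi_j)$ for all $\rho\in U$. By the Cayley--Hamilton theorem, for all $j$ and all $n\in\Z$ we have
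\begin{equation}\label{eq-powers}
\rho(c_j)^n=\alpha_{j,n}\,\rho(c_j)+\beta_{j,n}I\quad\text{on }W_0,\qquad\text{with constants }\alpha_{j,n},\beta_{j,n}\in k.
\end{equation}

Up to the action of $\Aff(X)$, each admissible quadrilateral $Q$ comes from a point $z$ that is joined to $o$ by a path of length $O(1)$ in $\HH^\circ$. By Proposition \ref{prop-time}, each of its six directions has the form $\xi=\gamma\xi_j$ of Lemma \ref{lemma-words}. For $\rho\in U$, the direction $f_\rho(\xi)$ is spanned by $\rho(\gamma)u_j(\rho)$. By \eqref{eq-powers}, this vector is given on $W_0$ by polynomials of degree $O(1)$ in the entries of $\rho$, with coefficients in $k$. Substituting into \eqref{eq-quad}, we obtain a polynomial equation $P_Q(\rho)=0$ of degree $O(1)$ over $k$.

Let $W\subset W_0$ be the set cut out by all the $P_Q$. It contains $\rho_0$. Its defining polynomials have degree $O(1)$ in $O(1)$ variables, so they span a finite-dimensional space over $k$. Summing the squares of a basis, we see that $W$ is the real zero set of a single polynomial $P$ of degree $O(1)$ over $k$.

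Let $\gamma$ be a product of at most three generators. Let $\Lambda$ be the set of $t\in\R$ such that $\tr^2\rho(\gamma)=t$ on some non-empty relatively open subset of $W$. Then $\Lambda$ is countable, and it contains $\tr^2\gamma$ by Proposition \ref{prop-rigid} applied to $\rho\in U\cap W$.

Membership in $\Lambda$ is a first-order condition on $t$ and the coefficients of $P$. We apply Tarski's elimination of quantifiers with these coefficients as free variables. This describes $\Lambda$ by sign conditions on polynomials in $k[t]$ of degree $O(1)$. As $\Lambda$ contains no interval, each of its points is a root of one of these polynomials that is not identically zero. Therefore $\tr\gamma$ has degree $O(1)$ over $k$.

The trace field of a finitely generated subgroup of $\SL_2(\R)$ is generated by the traces of the products of at most three generators. There are $O(1)$ such products, so
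\[
[K:K_0]\leq[Kk:k]\,[k:K_0]\ll1 .
\]
This proves Theorem \ref{thm-general}. \qed

\subsection{The algebraically primitive case}

By Lemma \ref{lemma-moduli} and Theorem \ref{thm-systole}, an algebraically primitive surface with $\operatorname{area}(V)\leq A$ satisfies the hypotheses of Theorem \ref{thm-general} with $\varepsilon=\min(1/2,\varepsilon(A))$. Theorem \ref{thm-main} follows. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
The Gauss--Bonnet formula gives $s\leq A/\pi+2$. Let $m$ be the largest cone order, or $1$ if there are no cone points. Theorem \ref{thm-main} gives
\begin{equation}\label{eq-genus}
g=[K:\Q]\leq C(A)\,m^{A/\pi+2}.
\end{equation}
By \cite[Corollary 1.4]{SW}, only finitely many curves of area at most $A$ have bounded genus. We may therefore assume that $m\geq2$.

A lift $\phi$ of an elliptic element of order $m$ is a holomorphic automorphism of the surface over its fixed point. It has order at least $m$, and the one-form of that surface is an eigenform. By \eqref{eq-splitting}, $\phi$ fixes no non-zero homology class. So the quotient by $\phi$ has genus $0$, and the first assertion follows from \eqref{eq-genus}.

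A rational number is a sum of a given number of unit fractions in only finitely many ways. Hence the Euler characteristic bounds $m$, and so bounds $g$. The second assertion now follows from \cite[Corollary 1.4]{SW} as well.
\end{proof}

\section{Remarks on other lattice surfaces}

The proof of Theorem \ref{thm-systole} does not need the full strength of algebraic primitivity. Let $\Pi$ be the projection onto $\bigoplus H_\sigma$ in \eqref{eq-splitting}. It suffices to control the denominator of $\Pi$.

\begin{proposition}
Let $X$ be a lattice surface with $\operatorname{area}(V)\leq A$ and all normalised moduli at least $\varepsilon$. Let $D$ be a positive integer such that $D\Pi$ preserves $H_1(X,\Z)$. Then the systole of $V$ is bounded below, and $[K:K_0]$ is bounded above, in terms of $A$, $\varepsilon$ and $D$.
\end{proposition}

\begin{proof}
Define $q$ by \eqref{eq-form}. Some power $\psi^n$ is a multitwist, and $nq(x,y)=\pm\langle(\psi_*^n-1)x,y\rangle$. So \eqref{eq-splitting} is orthogonal for $q$. On $\bigoplus H_\sigma$ we have $(\psi_*-1)^2=0$, hence $\psi_*^n-1=n(\psi_*-1)$. Thus $q$ is integral on the integral classes in this subspace.

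The computation \eqref{eq-short} shows that the integral class $\beta'=D\Pi\beta$ has $q(\beta',\beta')\leq2D^2A^2/\varepsilon$. The rest of Section \ref{sec-proof-systole} applies to $\beta'$ and bounds the systole. Theorem \ref{thm-general} then bounds the degree.
\end{proof}

We do not know whether the degree bound holds for all Teichm\"uller curves with a constant that depends only on the area. The lower bound for the moduli is essential to Lemma \ref{lemma-adjacent}, and with it to all of our control over Delaunay cells.

It would also be interesting to turn Corollary \ref{cor} into a classification. The curves of Bouw and M\"oller \cite{BM} form a two-parameter family of bounded area in which both cone orders can be large. An argument that isolates the regular polygons would have to use algebraic primitivity to exclude families of this kind.

\begin{thebibliography}{BCDT}

\bibitem[BHM]{BHM}
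M.~Bainbridge, P.~Habegger and M.~M\"oller, \emph{Teichm\"uller curves in genus three and just likely intersections in $\mathbf G_m^n\times\mathbf G_a^n$}, Publ. Math. IH\'ES \textbf{124} (2016).

\bibitem[BCDT]{BCDT}
M.~Belolipetsky, G.~Cosac, C.~D\'oria and G.~Teixeira Paula, \emph{Geometry and arithmetic of semi-arithmetic Fuchsian groups}, J. London Math. Soc. (2025).

\bibitem[Be]{bers}
L.~Bers, \emph{An extremal problem for quasiconformal mappings and a theorem by Thurston}, Acta Math. \textbf{141} (1978), 73--98.

\bibitem[BM]{BM}
I.~Bouw and M.~M\"oller, \emph{Teichm\"uller curves, triangle groups, and Lyapunov exponents}, Ann. of Math. \textbf{172} (2010), 139--185.

\bibitem[Ca]{calta}
K.~Calta, \emph{Veech surfaces and complete periodicity in genus two}, J. Amer. Math. Soc. \textbf{17} (2004), 871--908.

\bibitem[DM]{DM}
P.~Deligne and D.~Mumford, \emph{The irreducibility of the space of curves of given genus}, Publ. Math. IH\'ES \textbf{36} (1969), 75--109.

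\bibitem[DFG]{DFG}
E.~Duryev, C.~Fougeron and S.~Ghazouani, \emph{Dilation surfaces and their Veech groups}, J. Mod. Dyn. \textbf{14} (2019), 121--151.

\bibitem[EFW]{EFW}
A.~Eskin, S.~Filip and A.~Wright, \emph{The algebraic hull of the Kontsevich--Zorich cocycle}, Ann. of Math. \textbf{188} (2018), 281--313.

\bibitem[GS]{GS}
B.~Green and T.~Sanders, \emph{A quantitative version of the idempotent theorem in harmonic analysis}, Ann. of Math. \textbf{168} (2008), 1025--1054.

\bibitem[Lee]{lee}
M.~Lee, \emph{Complete classification of algebraically primitive Teichm\"uller curves in $\Omega\mathcal M_g(g-1,g-1)^{\mathrm{hyp}}$}, arXiv:2609.24587.

\bibitem[Lei]{leininger}
C.~J.~Leininger, \emph{On groups generated by two positive multi-twists: Teichm\"uller curves and Lehmer's number}, Geom. Topol. \textbf{8} (2004), 1301--1359.

\bibitem[MaS]{masur-smillie}
H.~Masur and J.~Smillie, \emph{Hausdorff dimension of sets of nonergodic measured foliations}, Ann. of Math. \textbf{134} (1991), 455--543.

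\bibitem[MW]{MW}
C.~Matheus and A.~Wright, \emph{Hodge--Teichm\"uller planes and finiteness results for Teichm\"uller curves}, Duke Math. J. \textbf{164} (2015), 1041--1077.

\bibitem[McS]{MS}
J.~McKee and C.~Smyth, \emph{Integer symmetric matrices of small spectral radius and small Mahler measure}, Int. Math. Res. Not. (2012), 102--136.

\bibitem[McM]{mcmullen}
C.~T.~McMullen, \emph{Billiards and Teichm\"uller curves on Hilbert modular surfaces}, J. Amer. Math. Soc. \textbf{16} (2003), 857--885.

\bibitem[M\"o]{moeller}
M.~M\"oller, \emph{Variations of Hodge structures of a Teichm\"uller curve}, J. Amer. Math. Soc. \textbf{19} (2006), 327--344.

\bibitem[SW]{SW}
J.~Smillie and B.~Weiss, \emph{Finiteness results for flat surfaces: large cusps and short geodesics}, Comment. Math. Helv. \textbf{85} (2010), 313--336.

\bibitem[Th]{thurston}
W.~P.~Thurston, \emph{Minimal stretch maps between hyperbolic surfaces}, arXiv:math/9801039; also in Collected Works of William P. Thurston with Commentary, Vol.~I, Amer. Math. Soc., 2022.

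\bibitem[Ve]{veech}
W.~A.~Veech, \emph{Teichm\"uller curves in moduli space, Eisenstein series and an application to triangular billiards}, Invent. Math. \textbf{97} (1989), 553--583.

\end{thebibliography}

\end{document}
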